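\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Fil}{\on{Fil}}
\newcommand{\pH}{{}^pH}
\newcommand{\cG}{\check G}
\newcommand{\cH}{\check H}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\uP}{\underline{\mathcal P}}
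\newcommand{\uQ}{\underline{\mathcal Q}}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\bF}{\mathbf F}
\newcommand{\bM}{\mathbf M}
\newcommand{\OO}{\mathbb O}
\newcommand{\GG}{\mathbb G}
\newcommand{\sE}{\mathsf E}
\newcommand{\fa}{\mathfrak a}

\begin{document}

\title{The dual group of an automorphic sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group. We attach a reductive subgroup $\cH$ of the dual group $\cG$ to every irreducible perverse sheaf $\CP$ on the moduli of $G$-bundles on a curve, with arbitrary level structure, or on the space of quasimaps into an arbitrary affine $G$-variety. The ground field is $\mathbb C$, or else $\overline{\mathbb F}_q$ with $\CP$ pure. The group comes with an $N(\cH)/\cH$-local system, and the two govern the Hecke translates of $\CP$. The theory interpolates between that of Gaitsgory and Nadler for spherical varieties and that of Hecke eigensheaves. It constrains the eigensheaves that have a nonzero period against $\CP$, and it gives a Sato--Tate law for the automorphic family defined by $\CP$ when this family is tempered and compactly supported.
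\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $G$ be a connected reductive group with dual group $\cG$, and let $C$ be a smooth curve. A representation $V$ of $\cG$ turns a sheaf $\CP$ on the moduli of $G$-bundles into a family of sheaves, its Hecke translates, parametrized by the points of $C$. The structure of this family is understood in two very different situations.

\begin{enumerate}
\item If $\CP$ is a Hecke eigensheaf, the family is $V_\sigma\boxtimes\CP$. It does not move with the point, and it records a local system $\sigma$.
\item If $\CP$ is the basic sheaf on the space of quasimaps into an affine spherical variety $X$, the family decomposes as $V$ does under a reductive subgroup $\cH_X\subset\cG$. Only the summand given by the invariants stays still. This is the theorem of Gaitsgory and Nadler \cite{GN}.
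\end{enumerate}

The subgroup $\cH_X$ is a starting point of the relative Langlands program \cite{SV,KS,BZSV}, where it tells which functorial lifts a period can detect. Its construction relies on the classification of loops in $X$, on local models, and on a horospherical degeneration. One may ask which other automorphic objects have a dual group. We show that every irreducible perverse sheaf has one, and that the two situations above are the extremes of a single structure theorem.

In this generality there are no orbits to classify and no degeneration to supply a fiber functor. Instead we separate the summands of a Hecke translate that move with the point from those that do not. Fusion shows that the projector onto the latter satisfies the identity characterizing the Haar measure of a subgroup. That subgroup is $\cH$.

\medskip

Besides \cite{GN}, the closest earlier result is due to Jakob and Yun \cite[Appendix A]{JY}. They obtain formula \eqref{eqmain} below, with $\cH$ trivial, for certain categories with finitely many irreducible objects whose Hecke translates are perverse and do not move. Sheaves whose translates do not move are also the subject of the spectral decompositions in \cite{NY,AGKRRV}. For commutative groups, Tannakian groups of arbitrary perverse sheaves are studied in \cite{KW,Ka2,FFK}, and those works are the model for our equidistribution theorem.

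A preparatory step deals with the failure of Hecke functors to be exact. The expectation that this failure is measured by Arthur's $SL_2$ appears in \cite{FLN}. For the related filtrations by nilpotent orbits see \cite{AG,Ly,GLR}, and for the tempered case see \cite{FR}. Our treatment imitates the theory of cells \cite{B,BO}. The algebra $\CA$ of Sect.~\ref{secop} is an internal endomorphism algebra in the sense of \cite{O}, analogous to the Plancherel algebra of \cite{BZSV}. The identity satisfied by our projector is that of a group-like projection \cite{LV}.

\medskip

We should also say what is not proved. The theorem constructs $\cH$ but does not compute its root datum. For a spherical variety we show that $\cH$ and $\cH_X$ have the same dimension of invariants in every representation, but we do not prove that they are conjugate. The algebra $B$ of Theorem~\ref{thmmain} is determined only in the elliptic case.

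\subsection{Summary}

Fix $x_0\in C$ and write $\pi_1=\pi_1(C,x_0)$. Let $\CP$ be an irreducible perverse sheaf, pure if the characteristic is positive. We first attach to $\CP$ a homomorphism $\psi:SL_2\to\cG$, its type. Let $L$ be the centralizer of $\psi$, and let $V=\bigoplus V_k$ be the grading defined by $\psi$. An irreducible summand of a Hecke translate of $\CP$ is called principal if it has the same type as $\CP$. The principal summands at $x_0$ generate a semisimple category $\bQ$, the Hecke cell of $\CP$.

\begin{thm}
There are a canonical reductive subgroup $\cH\subset L$ and a semisimple homomorphism $\sigma:\pi_1\to N_L(\cH)/\cH$, up to conjugacy, with the following property. Let $S$ be the centralizer of $\sigma$, and let $K\subset L$ be its preimage. Then $\Rep(K)$ acts on $\bQ$, and the principal part of the $k$th perverse cohomology of the translate of $\CQ\in\bQ$ by $V$ at $x_0$ is $V_k\star\CQ$. As the point varies, the principal summands that do not move form the sheaf
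\begin{equation}\label{eqmain}
\bigoplus_{\CL}\ \CL\boxtimes\bigl(\Hom_{\pi_1}(\CL,V_k^{\cH})\star\CQ\bigr),
\end{equation}
where $\CL$ runs over the irreducible local systems on $C$.
\end{thm}

We call $\CP$ \emph{elliptic} if $S$ is finite modulo the image of the center $Z(\cG)$. In that case the cell can be described completely.

\begin{thm}
Over $\mathbb C$, let $\CP$ be elliptic and let $x_0$ be very general. Then $\bQ$ is the category of projective representations, with a fixed multiplier, of a finite index subgroup of $K$ containing $\cH$. If $K=\cH\cdot Z(\cG)$, then $\bQ\simeq\Rep(K)$, and $\CP$ is the trivial representation.
\end{thm}

There are two applications. If a Hecke eigensheaf has a nonzero finite-dimensional period against $\CP$, then its eigenvalue takes values in $N_{\cG}(\cH)$ and lifts $\sigma$ (Theorem~\ref{thmperiod}). Over a finite field, the trace functions of $\CP$ define a family of automorphic forms. If they are tempered and $\CP$ has quasi-compact support, the Satake parameters equidistribute along cosets of a compact form of $\cH$ as the constant field grows (Theorem~\ref{thmST}). This is an analogue, for such families, of the Sato--Tate conjecture of Sarnak, Shin and Templier \cite{SST}.

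\part{Main constructions}

This part contains the definitions and the precise statements. The proofs are collected in Part~2.

In Sect.~\ref{sechecke} we fix the setting. In Sect.~\ref{secconv} we define types and replace the Hecke functors by exact ones. In Sect.~\ref{sectann} we state the main theorem, and in Sect.~\ref{secapp} its applications.

\section{Hecke functors}\label{sechecke}

\subsection{Sheaves}

We work in one of two settings. In the first, the ground field and the coefficient field $\sE$ are both $\mathbb C$. In the second, the ground field is $\overline{\mathbb F}_q$ and $\sE=\overline{\mathbb Q}_\ell$.

A perverse sheaf is \emph{admissible} if it is a locally finite direct sum of irreducible ones. In the second setting we also require each irreducible summand to be a summand of a sheaf that comes from a pure one over a finite field.

\subsection{Quasimaps}

Let $\overline C$ be a smooth projective connected curve, $D$ an effective divisor, and $C\subset\overline C\setminus D$ a dense open subset. Let $\Bun_{G,D}$ be the stack of $G$-bundles trivialized over $D$. Let $X$ be an affine $G$-variety with a $G$-stable open subset $\mathring X$.

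For a finite set $I$, the ind-stack $Z_I$ classifies a point of $C^I$, a point of $\Bun_{G,D}$, and a section of the associated $X$-bundle away from the marked points that generically lies in $\mathring X$. Write $Z=Z_\emptyset$, and let $\pi$ denote the projections to $\Bun_{G,D}$. If $X$ is a point, then $Z_I=C^I\times\Bun_{G,D}$, and the reader may keep this case in mind.

Let $Y$ be the fiber of $Z_{\{1\}}$ over $x_0$. Let $Y_C\to C$ be the restriction of $Z_{\{1,2\}}$ to $\{x_0\}\times C$. We have closed embeddings $Z\subset Y$ and $C\times Y\subset Y_C$, and the fiber of $Y_C$ over $x_0$ is $Y$. Let $r$ be restriction to this fiber, shifted by $[-1]$. For a local system $\CL$ on $C$, we abbreviate $\CL[1]\boxtimes\CQ$ to $\CL\boxtimes\CQ$. We write $\uQ$ when $\CL$ is trivial of rank one.

\subsection{Standard properties}

For $V\in\Rep(\cG)$, let $H^\circ_V$ be the Hecke functor at $x_0$, acting on sheaves on $Y$ or on $Y_C$. Let $H_V$ be the Hecke functor at the moving point, acting on sheaves on $Y_C$. We use the following facts.

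\begin{enumerate}
\item[(H1)] These are monoidal actions of $\Rep(\cG)$. They commute with tensoring by local systems on $C$, and $r$ intertwines both $H$ and $H^\circ$ with $H^\circ$. Fusion gives an isomorphism $H_VH^\circ_{V'}\simeq H^\circ_{V'}H_V$ whose fiber at $x_0$ is the commutativity constraint \cite{MV}.
\item[(H2)] A Hecke translate of an admissible sheaf is the sum of its shifted perverse cohomology sheaves, and these are admissible. They satisfy hard Lefschetz for the Chern class of the determinant line bundle.
\item[(H3)] Hecke functors preserve universal local acyclicity (ULA) over $C$.
\end{enumerate}

Property (H2) is the decomposition theorem for a projective morphism, due to \cite{M} in the first setting and \cite{BBD} in the second. It applies because our stacks are locally quotients of schemes by connected groups.

From now on, $\CP$ is an irreducible admissible perverse sheaf on $Z$. Let $\bS$ be the category of direct summands of finite sums of shifts of the objects $H^\circ_V\CP$. Let $\bS_C$ be defined in the same way from the objects $H_V(\CL\boxtimes\CQ)$, with $\CQ\in\bS$ and $\CL$ admissible. Both categories are stable under the Hecke functors. By (H3), the functor $r:\bS_C\to\bS$ commutes with perverse cohomology.

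By (H3) again, the irreducible objects of $\bS_C$ are middle extensions from any dense open subset of $C$. If such an object has the form $\CL\boxtimes\CQ$ over an open subset, then $\CL$ extends to a local system on $C$. We may therefore shrink $C$ around $x_0$, and we assume that it has an \'etale coordinate.

\subsection{Polynomial maps}

Let $\GG=\cG\times\mathbb G_m$ act on $\cg$, with $t\in\mathbb G_m$ acting by $t^{-2}$. Representations of $\GG$ are graded representations of $\cG$. We write $V[k]$ for $V$ placed in degree $-k$, and set $H_{V[k]}=H_V[k]$.

Let $\bF$ be the category of equivariant bundles $V\otimes\CO_{\cg}$ with $V\in\Rep(\GG)$. Its morphisms are equivariant polynomial maps $\cg\to\Hom(V,V')$. The action of $\cg$ on $V$ is a morphism $\xi_V:V\to V[2]$.

By the derived Satake equivalence (\cite[Theorems 4 and 5]{BF}, \cite[Sect.~12]{AG}), the Satake functor extends to a monoidal functor on the analogous category for $\cg^*$. The Chern class of the determinant line bundle is natural in $V$ and additive under convolution. It is therefore given by an equivariant linear map $\cg^*\to\cg$. Pulling back along this map, we extend each of our Hecke actions to a monoidal action of $\bF$ in which $\xi_V$ acts by the Chern class.

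The coordinate is used to make $\bF$ act at the moving point. The action at any given point does not depend on it, because the automorphism group of the pointed formal disk is connected.

\section{Convolution}\label{secconv}

\subsection{Types}

Consider one of the three actions of $\bF$, on $\bS$ or on $\bS_C$, and denote it by $H$. Let $\fa\subset\CO(\cg)$ be a $\GG$-stable ideal, generated by a finite-dimensional subrepresentation $J$. The inclusion of $J$ gives a natural transformation $\mu_J:H_J\to\on{Id}$. We call $\fa$ \emph{invertible} on an irreducible perverse sheaf $\CQ$ if $\mu_J(\CQ)$ is a split epimorphism.

\begin{lem}\label{lemtype}
There is a unique nilpotent orbit $\OO(\CQ)\subset\cg$ such that $\fa$ is invertible on $\CQ$ exactly when it does not vanish on $\OO(\CQ)$. If $\CQ'$ is an irreducible summand of $\pH^k(H_V\CQ)$, then the closure of $\OO(\CQ')$ contains $\OO(\CQ)$.
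\end{lem}

We call $\OO(\CQ)$ the \emph{type} of $\CQ$. Put $\OO=\OO(\CP)$. Choose $e\in\OO$ and a corresponding homomorphism $\psi:SL_2\to\cG$, with diagonal cocharacter $h$. Let $L$ be the centralizer of $\psi$. The weight spaces $V_k$ of $h$ are representations of $L$.

\subsection{The Hecke cell}

An irreducible object of $\bS$ or $\bS_C$ is \emph{principal} if it has type $\OO$. On $\bS_C$ we take the type for the moving point. Let $\bQ\subset\bS$ and $\bQ_C\subset\bS_C$ consist of the perverse sheaves all of whose irreducible summands are principal.

\begin{thm}\label{thmconv}\hfill
\begin{enumerate}
\item There are monoidal actions $T^\circ$ of $\Rep(L)$ on $\bQ$, and $T$, $T^\circ$ of $\Rep(L)$ on $\bQ_C$. The functor $T_{V_k}$ is the principal part of $\pH^k\circ H_V$, and likewise for $T^\circ$. Objects of $\bQ$ and $\bQ_C$ have finite length.
\item The functor $r:\bQ_C\to\bQ$ is faithful and intertwines both actions with $T^\circ$. The actions commute with tensoring by admissible local systems, and $T^\circ$ commutes with $\CQ\mapsto\CL\boxtimes\CQ$.
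\item For $\CR\in\bQ_C$ there is an isomorphism $T_WT^\circ_{W'}\CR\simeq T^\circ_{W'}T_W\CR$ whose fiber at $x_0$ is given by the symmetry of $W\otimes W'$.
\end{enumerate}
\end{thm}

Since $\Rep(L)$ is rigid, $T_{W^*}$ is both left and right adjoint to $T_W$. We write $T_{W,x}\CP$ for the fiber of $T_W\uP$ at $x\in C$.

\section{Tannakian formalism}\label{sectann}

\subsection{The constant part}

Call an irreducible object of $\bQ_C$ \emph{constant} if it has the form $\CL\boxtimes\CQ$. The \emph{constant part} of an object of $\bQ_C$ is the sum of its constant summands.

An element $\gamma\in\pi_1$ defines an endomorphism $m(\gamma)$ of the functor $r$. It acts by monodromy on $\CL_{x_0}\otimes\CQ$, and by zero on the fibers of nonconstant irreducible objects. Evaluating it on $T_W\uQ$, we get a natural endomorphism $m_W(\gamma)$ of $T^\circ_W\CQ$.

\subsection{The associated subgroup}

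We call a homomorphism \emph{semisimple} if the Zariski closure of its image is reductive. The following is the main result.

\begin{thm}\label{thmmain}
There are a reductive subgroup $\cH\subset L$ and a semisimple homomorphism $\sigma:\pi_1\to N_L(\cH)/\cH$ with the properties below. Here $S$ is the centralizer of $\sigma$, and $K\subset L$ is its preimage.
\begin{enumerate}
\item The action $T^\circ$ factors through an action $\star$ of $\Rep(K)$ on $\bQ$. The operator $m_W(\gamma)$ is induced by the projection $W\to W^{\cH}$ followed by $\sigma(\gamma)$. In particular, the constant part of $T_W\uQ$ is
\[
\bigoplus_\CL\ \CL\boxtimes\bigl(\Hom_{\pi_1}(\CL,W^{\cH})\star\CQ\bigr).
\]
\item There is an algebra $B$ with a rational action of $S$ and $B^S=\sE$ such that, for any $W,W'\in\Rep(L)$ and all but finitely many $x\in C$,
\[
\Hom(T_{W,x}\CP,T_{W',x}\CP)\simeq\bigl(\Hom_{\cH}(W,W')\otimes B\bigr)^S,
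\]
compatibly with composition.
\item Over $\mathbb C$, for $x_0$ outside a countable set, $\bQ$ is the category of finitely generated projective $K$-equivariant $B$-modules, and $\CP$ corresponds to $B$.
\item If $\CP$ is elliptic, then $B=\on{Ind}_{K'}^K\End(\rho)$, where $K'\subset K$ has finite index and $\rho$ is an irreducible projective representation of $K'/\cH$. The category in \textup{(3)} is then that of projective representations of $K'$ with the multiplier of $\rho$. If $K=\cH\cdot Z(\cG)$, then $B=\sE$.
\end{enumerate}
Up to conjugacy, the construction of $(\psi,\cH,\sigma)$ is independent of all choices, including that of $x_0$.
\end{thm}

\begin{example}
If all principal summands are constant, then $\cH$ is trivial. The pair $(\sigma,\psi)$ is then an Arthur parameter, and $S$ is its centralizer.
\end{example}

\begin{example}
Let $G=\mathbb G_m$, $\overline C=\mathbb P^1$ and $D=2\infty$, so that $\Bun_{G,D}=\mathbb Z\times\mathbb G_a$. Let $\CP$ be the skyscraper at the origin. Its $n$th translate at $x$ is the skyscraper at $(n,nx)$. Thus $\cH=\mathbb G_m$ over $\mathbb C$, while $\cH=\mu_p$ in characteristic $p$. In particular, $\cH$ need not be connected.
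\end{example}

\section{Applications}\label{secapp}

\subsection{Periods}

Let $\tau:\pi_1\to\cG$ be a local system. Let $\CF$ be a constructible complex on $\Bun_{G,D}$ with isomorphisms $H_V\underline\CF\simeq V_\tau\boxtimes\CF$ that are natural and monoidal in $V$. Its period against $\CP$ is the graded space
\[
\Pi=\bigoplus_i\Hom(\pi_!\CP,\CF[i]).
\]

\begin{thm}\label{thmperiod}
Suppose that $\Pi$ is nonzero and vanishes in large degrees. Then $\psi$ is trivial, and $\tau$ is conjugate to a homomorphism $\pi_1\to N_{\cG}(\cH)$ lifting $\sigma$.
\end{thm}

\subsection{Equidistribution}

Let $X$ be a point, let $G$ be split, and let the curve and $D$ be defined over $\mathbb F_q$. Fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Suppose that $\CP$ has quasi-compact support and comes from a perverse sheaf over $\mathbb F_q$ that is pure of weight zero.

Let $f_n$ be the trace function of $\CP$ on $\Bun_{G,D}(\mathbb F_{q^n})$. For $x\in C(\mathbb F_{q^n})$, let $h_{V,x}$ be the usual Hecke operator. The spectral measure $\omega_{n,x}$ of $f_n$ is the probability measure on semisimple classes in $\cG$ such that
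\[
\int\tr_V\,d\omega_{n,x}=\langle h_{V,x}f_n,f_n\rangle/\langle f_n,f_n\rangle .
\]
We call the family \emph{tempered} if all these measures are supported on classes of compact elements. By \cite{La}, this holds if $G=PGL_m$ and the $f_n$ are cuspidal.

Fix a maximal compact subgroup $K_c\subset K$, and put $\cH_c=\cH\cap K_c$.

\begin{thm}\label{thmST}
Suppose that the family is tempered. Then $\psi$ is trivial. For each $n$ and $x$ there are a compact element $g_{n,x}\in\cG$ normalizing $K_c$ and $\cH_c$, and an $\cH_c$-invariant probability measure $\nu_{n,x}$ on $g_{n,x}K_c$, with the following property. For every $V\in\Rep(\cG)$, and all $x$ outside a finite set depending only on $V$,
\[
\int\tr_V\,d\omega_{n,x}=\int\tr_V\,d\nu_{n,x}+O_V(q^{-n/2}).
\]
\end{thm}

If $\cH=\cG$, then $\nu_{n,x}$ is Haar measure. If $S$ is finite, it is a convex combination of at most $|S|$ translates of the Haar measure of $\cH_c$.

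\subsection{Spherical varieties}

Work over $\mathbb C$ with $D=0$. Let $X$ be spherical, and let $\mathring X$ be its open orbit.

\begin{prop}\label{propsph}
Let $\CP$ be the intersection complex of a component of the closure of the untwisted basic stratum of \cite{GN}. Then $\sigma$ is trivial, and $\dim V^{\cH}=\dim V^{\cH_X}$ for every $V\in\Rep(\cG)$.
\end{prop}

\part{Proofs}

In Sect.~\ref{secexact} we prove the statements of Sect.~\ref{secconv}. The main tool there is hard Lefschetz. In Sect.~\ref{secgroup} we construct the dual group, and in Sect.~\ref{secproofapp} we deduce the applications.

\section{Exactness of convolution}\label{secexact}

\subsection{Proof of Lemma~\ref{lemtype}}

By (H2), the map $\mu_J(\CQ)$ splits if and only if $\pH^0\mu_J(\CQ)\ne0$. If $J'\subset\fa$, then $\mu_{J'}$ factors through $\mu_J$. So invertibility does not depend on $J$, and it passes to larger ideals.

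The first form of the condition shows that a product of invertible ideals is invertible. The second shows that a sum of two non-invertible ideals is not invertible. Hence there is a largest non-invertible stable ideal, and it is prime because $\GG$ is connected. It contains every invariant of degree $2d>0$, since $\pH^0(\CQ[-2d])=0$. It is therefore the ideal of the closure of a nilpotent orbit.

The symmetry of $\bF$ identifies $\mu_J(H_V\CQ)$ with $H_V(\mu_J(\CQ))$. So an ideal that is invertible on $\CQ$ is invertible on all summands of $H_V\CQ$. This gives the last assertion. \qed

\subsection{Restriction to the orbit}

Fix one of the three actions $H$. Suppose that some irreducible objects are \emph{marked}, in such a way that:
\begin{enumerate}
\item[(i)] every marked object has type $\OO$;
\item[(ii)] translates of unmarked objects have no marked summands.
\end{enumerate}
Let $\bM$ be the semisimple category of perverse objects with only marked summands. Let $\Phi^k$ denote the marked part of $\pH^k$, and put $\Phi^k_V=\Phi^k\circ H_V$.

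\begin{prop}\label{propexact}
There is a monoidal action $T$ of $\Rep(L)$ on $\bM$, with isomorphisms $\Phi^k_V\simeq T_{V_k}$ under which a polynomial map $p$ acts by $p(e)$.
\end{prop}

The construction will be compatible with every functor that commutes with perverse cohomology and with $\bF$, and preserves both marked and unmarked summands.

\begin{proof}
\emph{Step 1: extension to the stabilizer of $e$.} The objects of $\bF$ are projective generators of the category of equivariant coherent sheaves on $\cg$. Hence $V\mapsto\Phi^0_V$ extends uniquely to a right exact functor $\CG\mapsto t_\CG$ from that category to the endofunctors of $\bM$. For marked irreducible $\CQ$ and $\CQ'$ we have
\[
\Hom(\CQ',t_\CG\CQ)=(\CG\otimes_{\CO(\cg)}M)^{\GG},\qquad
M=\bigoplus_{V\in\on{Irr}\GG}V^*\otimes\Hom(\CQ',\Phi^0_V\CQ).
\]

Let $J$ generate the ideal of $\overline\OO$. The map $\mu_J(H_V\CQ)$ is the direct sum of the maps $\mu_J$ for the summands of $H_V\CQ$. By (i), it is zero on the marked part of perverse cohomology. So $M$ is a module over $\CO(\overline\OO)$.

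Now let $J$ generate the ideal $\fa$ of $\overline\OO\setminus\OO$. This ideal is invertible on $\CQ$, so $\mu_J(\CQ)$ has a section $s$. The maps $H_V(s)$ are natural in $V\in\bF$, and hence give an $\CO(\cg)$-linear section of $J\otimes M\to M$. In other words,
\[
\on{id}_M=\sum_j a_js_j,\qquad a_j\in\fa,\quad s_j\in\End_{\CO(\cg)}(M).
\]
It follows that a module $\on{Tor}_i^{\CO(\overline\OO)}(\CG,M)$ is zero whenever it is killed by a power of $\fa$. This applies for $i=0$ if $\CG$ is supported on the boundary. It applies for $i=1$ to every equivariant coherent $\CG$ on $\overline\OO$, since such a sheaf is locally free on $\OO$.

Thus $t$ is exact on sheaves on $\overline\OO$ and kills those supported on the boundary. It descends to an exact functor on equivariant sheaves on $\OO$, that is, on $\Rep(\GG_e)$, where $\GG_e$ is the stabilizer of $e$.

\medskip

\emph{Step 2: only weight zero survives.} We have $\GG_e=U_e\rtimes(L\times\mathbb G_m)$, where $\mathbb G_m$ is embedded by $(h,\on{id})$. The unipotent group $U_e$ raises $\mathbb G_m$-weights. The subquotient $V_j[k]$ of $V[k]$ has weight $j-k$.

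Consider the object $\bigoplus_k\Phi^k_V\CQ=\bigoplus_kt_{V[k]}\CQ$ with its nilpotent operator $\xi_V$. The decreasing filtration by the subobjects $\bigoplus_kt_{V_{\ge j}[k]}\CQ$ is the weight filtration of $\xi_V$, because $t$ is exact and $e^j:V_{-j}\to V_j$ is an isomorphism. By hard Lefschetz, the filtration by $\bigoplus_{k\ge j}\Phi^k_V\CQ$ is also the weight filtration. The weight filtration is unique, so $t_{V_j[k]}=0$ for $j\ne k$.

Every irreducible representation of $L$ occurs in some $V_j$. Hence $t$ kills all representations of pure nonzero weight. Let $T$ be the restriction of $t$ to $\Rep(L)$, placed in weight zero. For $W\in\Rep(\GG_e)$, the maps $W\leftarrow W_{\ge0}\to W_0$ give $t_W\simeq T_{W_0}$. In particular $\Phi^k_V\simeq T_{V_k}$, and a polynomial map $p$ acts by $p(e)$.

\medskip

\emph{Step 3: the monoidal structure.} Put $\Xi^n=\Phi^n(H_VH_{V'}\CQ)$. Let $\Fil^k\Xi^n$ be the image of $\Phi^n(H_V\,{}^p\tau_{\le n-k}H_{V'}\CQ)$. The truncation triangles split, so by (ii)
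\[
\on{gr}^k\,\Xi^{k+l}=\Phi^k_V\Phi^l_{V'}\CQ .
\]
The operator $\xi_V\otimes1$ raises $\Fil$ by two, and it satisfies hard Lefschetz on the graded pieces. So $\Fil$ is its weight filtration.

On the other hand, Step 2 identifies $\bigoplus_n\Xi^n$ with $T_{V\otimes V'}\CQ$, and this operator with $e\otimes1$. Therefore $\Fil^k=T_{V_{\ge k}\otimes V'}\CQ$, and we obtain isomorphisms
\[
\phi:T_{V_k}T_{V'_l}\xrightarrow{\ \sim\ }T_{V_k\otimes V'_l}.
\]
They are natural for polynomial maps in $V$ and in $V'$, since those maps respect the filtration.

The expressions $T_{W_0}T_{W'_0}$ and $T_{W_0\otimes W'_0}$ are exact in each of $W,W'\in\Rep(\GG_e)$. A natural isomorphism between them on $\bF\times\bF$ extends by right exactness to all coherent sheaves, and then descends to $\OO$. So $\phi$ extends to a natural isomorphism on $\Rep(L)\times\Rep(L)$.

It remains to check associativity. The definition of $\phi$ has the following consequence.
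\begin{quote}
$(*)$ For $\CQ'\in\bM$ and any $j:\CQ'[-l]\to H_{V'}\CQ$, the component of $\Phi^{k+l}(H_Vj)$ in $T_{V_k\otimes V'_l}\CQ$ is $\phi\circ T_{V_k}(\Phi^lj)$.
\end{quote}
Put $\CQ''=T_{V''_m}\CQ$ and $\CQ'=T_{V'_l}\CQ''$. Choose maps $j'':\CQ''[-m]\to H_{V''}\CQ$ and $j':\CQ'[-l]\to H_{V'}\CQ''$ inducing the inclusions on perverse cohomology. Let $j=H_{V'}(j'')\circ j'[-m]$. We compute the component of $\Phi^{k+l+m}(H_Vj)$ in $T_{V_k\otimes V'_l\otimes V''_m}\CQ$ in two ways.

Applying $(*)$ to $j$ and then to $j''$ gives $\phi_{V_k,V'_l\otimes V''_m}\circ T_{V_k}(\phi_{V'_l,V''_m})$. Factoring $H_Vj$ and applying $(*)$ to each factor gives $\phi_{V_k\otimes V'_l,V''_m}\circ\phi_{V_k,V'_l}$. Both computations use the naturality of $\phi$ on $\Rep(L)$. So the two composites agree. This suffices, as the $V_k$ generate $\Rep(L)$ under sums and summands.
\end{proof}

\subsection{Proof of Theorem~\ref{thmconv}}

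Let $\CR\in\bS_C$ be irreducible with $r\CR\ne0$. The functor $r$ preserves split epimorphisms, and it preserves maps that vanish on $\pH^0$. Hence every summand of $r\CR$ has the same type as $\CR$, for either action. In particular, $\CL\boxtimes\CQ$ has the type of $\CQ$.

By Lemma~\ref{lemtype}, the principal objects now satisfy (i) and (ii) for $H^\circ$ on $\bS$ and for $H$ on $\bS_C$. Proposition~\ref{propexact} gives $T^\circ$ on $\bQ$ and $T$ on $\bQ_C$.

Let $\CR\in\bS_C$ be principal and irreducible. It is a summand of some $T_W(\CL\boxtimes\CQ)$ with $\CL$ and $\CQ$ irreducible. By adjunction, $\CL\boxtimes\CQ$ is a summand of $T_{W^*}\CR$. So some Hecke translate of $r\CR$ is nonzero, and hence $r\CR\ne0$.

Thus $r$ is faithful on $\bQ_C$, and an irreducible $\CR\in\bS_C$ is principal exactly when $r\CR$ has a principal summand. This description gives (i) and (ii) for $H^\circ$ on $\bS_C$, and hence the third action. It also gives the compatibilities in (2).

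The space $\End(T^\circ_W\CP)=\Hom(\CP,T^\circ_{W^*\otimes W}\CP)$ is finite-dimensional. So objects of $\bQ$ have finite length. The same holds in $\bQ_C$, since $r$ is faithful.

For (3), consider
\[
\Xi=\bigoplus_n\Phi^n(H_VH^\circ_{V'}\CR)\simeq\bigoplus_n\Phi^n(H^\circ_{V'}H_V\CR).
\]
The two orders of composition define two filtrations of $\Xi$, as in Step 3. Their graded pieces are $T_{V_k}T^\circ_{V'_l}\CR$ and $T^\circ_{V'_l}T_{V_k}\CR$. By (H1) and Step 3, on the fiber $r\Xi=T^\circ_{V\otimes V'}r\CR$ they are the filtrations by $V_{\ge k}\otimes V'$ and by $V\otimes V'_{\ge l}$.

Since $r$ is exact and faithful, the intersection of the $k$th step of the first filtration with the $l$th step of the second, in degree $k+l$, maps isomorphically to both graded pieces. The resulting isomorphism has the symmetry as its fiber. It commutes with the idempotents of $\End_L(V_k)$ and $\End_L(V'_l)$, as can be checked on the fiber. This proves (3) for all $W$ and $W'$. \qed

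\section{Construction of the dual group}\label{secgroup}

\subsection{A localization lemma}

The following is a variant of a standard fact on algebras without invariant ideals; compare \cite{B}.

\begin{lem}\label{lemloc}
Let $\CA\ne0$ be an algebra of countable dimension with a rational action of $L$, and with no nonzero proper stable left ideal. Let $R\subset\CA$ be a stable central subalgebra.
\begin{enumerate}
\item The characters $z:R\to\sE$ whose orbit map $R\to\CO(L)$ is injective form a single $L$-orbit. If $K$ is the stabilizer of one of them, there are a $K$-algebra $\widetilde B$ and an isomorphism $\CA\simeq(\CO(L)\otimes\widetilde B)^K$ extending the orbit map $R\to\CO(L/K)$.
\item If $R=\CA$, then $\CA\simeq\CO(L/K)$ and $K$ is reductive.
\end{enumerate}
\end{lem}

\begin{proof}
The field $\sE$ is uncountable and algebraically closed. So $R$ acts on a simple $\CA$-module through a character $z$. A nonzero stable ideal of $R$ generates $\CA$, and hence cannot lie in $\ker z$. Thus the orbit map of $z$ is injective.

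Let $R'\subset R$ be a finitely generated stable subalgebra, large enough that $z|_{R'}$ has stabilizer $K$. Then $L/K$ is the dense open orbit in $\on{Spec}R'$. Any other character with injective orbit map restricts to a point of this orbit. Letting $R'$ grow shows that it is conjugate to $z$.

The ideal of the complement of the orbit generates $\CA$. So the Koszul complexes of $\CA$ on powers of its generators are acyclic, and $\CA$ is the algebra of sections of its restriction to $L/K$. This restriction is an equivariant sheaf of algebras, and we take $\widetilde B$ to be its fiber. Enlarging $R'$ changes nothing, which proves (1).

Suppose $R=\CA$. Choose a finitely generated stable $R''\supset R'$ in which the boundary ideal generates the unit ideal. Then $\on{Spec}R''$ is reduced and maps to $L/K$, and this map has a section with dense image. So $\on{Spec}R''=L/K$. It follows that $R=\CO(L/K)$ and that $L/K$ is affine. By Matsushima's criterion, $K$ is reductive.
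\end{proof}

\subsection{The monodromy operators}\label{secop}

Define
\[
\CA=\bigoplus_{W\in\on{Irr}L}W^*\otimes\Hom(\CP,T^\circ_W\CP).
\]
The monoidal structure makes $\CA$ an $L$-algebra for which
\begin{equation}\label{eqhom}
\Hom(T^\circ_W\CP,T^\circ_{W'}\CP)=(\Hom(W,W')\otimes\CA)^L,
\end{equation}
with composition given by the product. A nonzero map $\CP\to T^\circ_W\CP$ has a left inverse. Hence $\CA$ has no nonzero proper stable left ideal.

By \eqref{eqhom}, we may regard $m_W(\gamma)$ as a matrix with entries in $\CA$. Put $\epsilon_W=m_W(1)$.

\begin{lem}\label{lemrel}
The entries of $m_W(\gamma)$ are central. The matrices are natural in $W$, equal to $1$ for the trivial representation, and multiplicative in $\gamma$. Moreover,
\begin{equation}\label{eqgroup}
m_{W\otimes W'}(\gamma)\,(1\otimes\epsilon_{W'})=m_W(\gamma)\otimes m_{W'}(\gamma).
\end{equation}
\end{lem}

\begin{proof}
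The second sentence is immediate from the definition.

The functor $T^\circ_U$ takes $\CL\boxtimes\CQ$ to $\CL\boxtimes T^\circ_U\CQ$, and the same holds for its adjoint. So $T^\circ_U$ also preserves objects without constant summands. It therefore commutes with $m(\gamma)$.

Apply this to $T_W\uP$, and use Theorem~\ref{thmconv}(3). We find that the symmetry of $U\otimes W$ identifies $T^\circ_U(m_W(\gamma))$ with the value of $m_W(\gamma)$ on the object $T^\circ_U\CP$. By naturality, that value intertwines the maps $T^\circ_W(a)$ for $a:\CP\to T^\circ_U\CP$. This says that the entries of $m_W(\gamma)$ commute with those of $a$. So they are central.

For \eqref{eqgroup}, write the constant part of $T_{W'}\uP$ as $\bigoplus_i\CL_i\boxtimes\CQ_i$. The idempotent $1\otimes\epsilon_{W'}$ cuts out the fiber of the summand
\[
T_W\Bigl(\bigoplus_i\CL_i\boxtimes\CQ_i\Bigr)=\bigoplus_i\CL_i\otimes T_W\uQ_i
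\]
of $T_{W\otimes W'}\uP$. Tensoring with $\CL_i$ or with its dual preserves constant objects. So the constant part of $\CL_i\otimes T_W\uQ_i$ is $\CL_i$ tensored with that of $T_W\uQ_i$. Its monodromy is the product of the two monodromies, which is \eqref{eqgroup}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmmain}(1)}

Let $R\subset\CA$ be generated by the entries of all the $m_W(\gamma)$. Choose $z$, $K$ and $\widetilde B$ as in Lemma~\ref{lemloc}. Applying $z$, we obtain operators on the spaces $W$ that satisfy the relations of Lemma~\ref{lemrel}. We keep the same names for them.

Define an operator $E$ on $\CO(L)$ by sending the matrix coefficient $\langle w^*,gw\rangle$ to $\langle w^*,g\epsilon_Ww\rangle$. It is a projector, it commutes with left translations, and $E(1)=1$. For $\gamma=1$, relation \eqref{eqgroup} reads
\[
E(f\cdot Ef')=Ef\cdot Ef'.
\]
So the image $A$ of $E$ is a stable subalgebra, and $E$ is $A$-linear. A nonzero stable ideal of $A$ generates $\CO(L)$. Applying $E$ shows that it is all of $A$. By Lemma~\ref{lemloc}(2), applied with evaluation at $1$, we get $A=\CO(L/\cH)$ for a reductive subgroup $\cH\subset L$.

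The functional $f\mapsto Ef(1)$ is invariant under left translation by $\cH$. It kills the ideal of $\cH$, since that ideal is generated by the elements of $A$ vanishing at $1$. So it is the invariant integral on $\cH$, and $\epsilon_W$ is the equivariant projection onto $W^{\cH}$.

By \eqref{eqgroup}, the operators $m_W(\gamma)$ define an $L$-equivariant algebra automorphism of $\CO(L/\cH)=\bigoplus W^*\otimes W^{\cH}$. Such an automorphism is given by an element $\sigma(\gamma)\in N_L(\cH)/\cH$. Thus $\sigma$ is a homomorphism, and $m_W(\gamma)=\sigma(\gamma)\epsilon_W$.

The group algebra of $\pi_1$ acts on $W^{\cH}$ through its image in the endomorphisms of the fiber of the constant part of $T_W\uP$. Hence $W^{\cH}$ is a direct sum of irreducible local systems occurring in that part. So $\sigma$ is semisimple, and it is continuous in the $\ell$-adic setting.

The stabilizer $K$ of $z$ consists of the elements of $L$ that commute with all the $\sigma(\gamma)\epsilon_W$. This is the preimage of $S$. It is reductive, because normalizers and centralizers of reductive subgroups in reductive groups are reductive.

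Every object of $\bQ$ is a summand of some $T^\circ_W\CP$. By \eqref{eqhom} and Lemma~\ref{lemloc}, the rule $T^\circ_W\CP\mapsto W\otimes\widetilde B$ identifies $\bQ$ with the category of finitely generated projective $K$-equivariant $\widetilde B$-modules. Tensor product gives the action $\star$ of $\Rep(K)$, and $m_W(\gamma)$ becomes $\sigma(\gamma)\epsilon_W\otimes1$. Decomposing the image of $\epsilon_W$ under $\pi_1$ gives the formula for the constant part. \qed

\subsection{Moving the point}\label{secmove}

The object $T_W\uP$ lives on $Z_{\{1\}}$, and neither it nor its constant part involves $x_0$. Let $\CE_W\boxtimes\CP$ be the sum of its constant summands with second factor $\CP$. Composition makes
\[
\CE=\bigoplus_{W\in\on{Irr}L}W^*\otimes\CE_W
\]
a local system of $L$-algebras on $C$. Put $B=\widetilde B^{\cH}$. By part (1), the fiber of $\CE$ at $x_0$ is the subalgebra
\begin{equation}\label{eqE}
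\CE_{x_0}=(\CO(L)\otimes B)^K\subset\CA .
\end{equation}
In particular $B^S=\End(\CP)=\sE$.

We first check independence of the base point. The type of $\CP$ at any point equals that of $\uP$, so $\psi$ does not depend on the point. For each irreducible $\CL$, the local system $\End(\CL)$ acts on the $\CL$-isotypic constant part of $T_W\uP$. By adjunction this gives a map $\End(\CL)\to\CE_{W^*\otimes W}$. At any base point, $m_W(\gamma)$ is the sum over $\CL$ of the images of $\gamma$ under these maps. So parallel transport in $\CE$ identifies the algebras $R$ at two base points, together with their generators. By Lemma~\ref{lemloc}(1), it identifies the pairs $(\cH,\sigma)$ up to conjugacy.

\begin{lem}\label{lemgen}
For each $W$, we have $\Hom(\CP,T_{W,x}\CP)=\CE_{W,x}$ for all but finitely many $x$.
\end{lem}

\begin{proof}
Let $\CR$ be an irreducible summand of $T_W\uP$ whose fiber $\CR_x$ contains $\CP$ for infinitely many $x$. We must show that $\CR$ is constant.

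The fibers are semisimple, so we may restrict to a quasi-compact open substack containing the product of $C$ with a nonempty open part of the support of $\CP$. By generic base change, over a dense open subset of $C$ the spaces $\Hom(\CP,\CR_x)$ are the stalks of a local system $\CL$, and there is an evaluation map $\CL\boxtimes\CP\to\CR$. This map is nonzero by assumption. So $\CR$ is the middle extension of a sheaf $\CL'\boxtimes\CP$. Since $\CR$ is ULA, $\CL'$ extends to a local system on $C$.
\end{proof}

Part (2) of Theorem~\ref{thmmain} follows from the lemma, adjunction and \eqref{eqE}. Over $\mathbb C$, the lemma applies to all $W$ at once if $x_0$ avoids a countable set. Then $\CA=\CE_{x_0}$ and $\widetilde B=B$, which gives (3).

For (4), note that a representation with nontrivial central character moves $\CP$ to another component of $\Bun_G$. So $Z(\cG)$ acts trivially on $\CA$, and hence on $B$. Each irreducible representation of $S$ has finite multiplicity in $B$. If $\CP$ is elliptic, it follows that $B$ is finite-dimensional.

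A nonzero stable left ideal of $B$ generates $\widetilde B$. Taking $\cH$-invariants shows that it equals $B$. So $B$ is semisimple, and $K$ permutes its simple factors transitively. Let $K'$ be the stabilizer of one factor $\End(\rho)$. Then $B=\on{Ind}_{K'}^K\End(\rho)$, and $\rho$ is irreducible because $B^K=\sE$. Morita equivalence gives the description of the category. If $K=\cH\cdot Z(\cG)$, then $K$ acts trivially on $B$, so $B=\sE$. This completes the proof of Theorem~\ref{thmmain}. \qed

\section{Proofs of the applications}\label{secproofapp}

\subsection{Proof of Theorem~\ref{thmperiod}}

For $\CQ\in\bS$, put $\Pi^i(\CQ)=\Hom(\pi_!\CQ,\CF[i])$. The functor $\pi_!$ commutes with Hecke functors, so $\Pi(H^\circ_V\CQ)=V^*\otimes\Pi(\CQ)$. In particular, $\Pi(\CQ)$ vanishes in large degrees for every $\CQ\in\bS$.

Suppose that $\CQ$ is irreducible of nonzero type. The ideal of the origin is invertible on $\CQ$, so $\CQ$ is a summand of $H^\circ_{\cg^*}\CQ[-2]$. Hence $\Pi^i(\CQ)$ embeds in $\cg\otimes\Pi^{i+2}(\CQ)$, and descending induction gives $\Pi(\CQ)=0$. We conclude that $\OO=0$ and $L=\cG$. We also see that $\Pi$ kills all non-principal objects.

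So we may replace $H^\circ_V$ by $T^\circ_V$ inside $\Pi$. An element $u\in\Pi^i(\CP)$ then gives maps
\[
u_V:\pi_!T^\circ_V\CP\to V\otimes\CF[i],
\]
natural and monoidal in $V$. Composition with these maps makes $\Pi$ a nonzero module over $\CA$.

The map $u_V$ is the fiber of a map $\pi_!T_V\uP\to V_\tau\boxtimes\CF[i]$. Its restriction to the constant part therefore commutes with monodromy:
\[
\tau(\gamma)\circ u_V\circ\epsilon_V=u_V\circ m_V(\gamma).
\]
This says that the entries of $\tau(\gamma)\epsilon_V-m_V(\gamma)$ annihilate $\Pi$. These entries lie in $\CO(\cG/K)\subset\CA$, so they have a common zero in $\cG/K$. After conjugating $\tau$, we may take this zero to be the base point. Then $\tau(\gamma)$ acts on each $V^{\cH}$ as $\sigma(\gamma)$ does. Since $\cH$ is the pointwise stabilizer of all the spaces $V^{\cH}$, we get $\tau(\gamma)\in\sigma(\gamma)\cH$. \qed

\subsection{Proof of Theorem~\ref{thmST}}

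We use the orthogonality relations for trace functions \cite[Chapter 1]{Ka1}. If $\CR$ and $\CR'$ are perverse, pure of weight zero and quasi-compactly supported, their trace functions over $\mathbb F_{q^n}$ satisfy
\begin{equation}\label{eqorth}
\langle f_\CR,f_{\CR'}\rangle=\tr\bigl(\on{Fr}_{q^n},\Hom(\CR',\CR)\bigr)+O(q^{-n/2}).
\end{equation}
On a quotient stack this follows from the statement for schemes, applied to an atlas. By constructibility, the implied constant is uniform in algebraic families.

Normalize the Satake sheaves to have weight zero. The trace function of the translate $H_{V,x}\CP$ is then $h_{V,x}f_n$ up to a sign. The sign is trivial whenever the translate lies on the component of $\CP$.

\medskip

\emph{Step 1: exactness.} Fix $x$, and let $a$ be the largest degree with $\pH^a(H_{V,x}\CP)\ne0$. This sheaf is pure of weight $a$. By \eqref{eqorth}, along a sequence of $n$ for which the Frobenius eigenvalues tend to $1$,
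\[
q^{-na}\|h_{V,x}f_n\|^2\longrightarrow\dim\End\bigl(\pH^a(H_{V,x}\CP)\bigr).
\]
Temperedness gives $\|h_{V,x}f_n\|\le\dim V\cdot\|f_n\|$, and $\|f_n\|\to1$. Hence $a=0$ and
\begin{equation}\label{eqbound}
\dim\Hom(\CP,H_{V,x}\CP)\le\dim V .
\end{equation}
By hard Lefschetz, all Hecke translates are perverse. So all types are zero, $L=\cG$, and $T_V=H_V$.

The local system $\CE$ is canonical, so it has a Weil structure, pure of weight zero. By \eqref{eqorth} and Lemma~\ref{lemgen}, outside a finite set of $x$ we have
\begin{equation}\label{eqmoment}
\int\tr_V\,d\omega_{n,x}=\tr(\on{Fr}_x,\CE_{V,x})+O_V(q^{-n/2}).
\end{equation}

\medskip

\emph{Step 2: Frobenius.} Take $x$ as the base point, so that $\CE_x=(\CO(\cG)\otimes B)^K$. Let $F$ be the semisimple part of $\on{Fr}_x$. It is an algebra automorphism, and its eigenvalues have absolute value one.

Frobenius permutes the operators $m_V(\gamma)$ and fixes $\epsilon_V$. So $F$ preserves $\CO(\cG/K)$, where it acts by translation by an element $g$ normalizing $K$ and $\cH$. Let $K^+$ be the Zariski closure of the group generated by $K$ and $g$. Then $K^+/K$ is diagonalizable. We may choose $g$ in a maximal compact subgroup $K^+_c\supset K_c$.

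Write $\CE_x=(\CO(\cG)\otimes B^+)^{K^+}$, where $B^+=\on{Ind}_K^{K^+}B$. The automorphism $F$ fixes $\CO(\cG/K^+)$, so it comes from a $K^+$-equivariant automorphism of $B^+$. Define a functional on the complexified representation ring of $K^+$ by
\[
\Lambda(U)=\tr\bigl(F,(U\otimes B^+)^{K^+}\bigr).
\]
For $V\in\Rep(\cG)$, the number $\Lambda(V)$ is the main term of \eqref{eqmoment}.

\medskip

\emph{Step 3: $\Lambda$ is a measure.} Let $U=\bigoplus U_i$ be a representation of $K^+$, with idempotents $p_i$. The algebra $\mathfrak D=(\End(U)\otimes B^+)^{K^+}$ is semisimple. Indeed, by Theorem~\ref{thmmain}(2) it is cut out by an idempotent from $\End(H_{V,x'}\CP)$, for $V\supset U$ and general $x'$. We have
\[
\Lambda(U_i^*\otimes U_j)=\tr(F,p_j\mathfrak Dp_i).
\]
Only the simple factors of $\mathfrak D$ preserved by $F$ contribute. On such a factor, $F$ is conjugation by a matrix $b$ that commutes with the $p_i$, and we may scale $b$ so that its eigenvalues have absolute value one. The contribution is then $\tr(bp_j)\overline{\tr(bp_i)}$. Thus $\Lambda$ is a positive functional, and $\Lambda(1)=1$.

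Each irreducible constituent of $U^{\otimes m}$ occurs in an irreducible representation of $\cG$ whose dimension is bounded by a polynomial in $m$. By \eqref{eqbound}, $|\Lambda(U^{\otimes m})|$ is at most $(\dim U)^m$ times a polynomial in $m$. The same bound holds after tensoring with a fixed representation. So, in the Hilbert space defined by $\Lambda$, multiplication by $U$ has norm at most $\dim U$.

By the spectral theorem, $\Lambda$ is integration against a probability measure on the semisimple classes $s$ of $K^+$ with $|\tr_U(s)|\le\dim U$ for all $U$. Testing on symmetric powers of a faithful representation and of its dual shows that these classes are compact. So $\Lambda$ is given by a conjugation-invariant probability measure $\nu_{n,x}$ on $K^+_c$.

The normal subgroup $\cH$ acts trivially on $B^+$. Hence $\Lambda$ kills every irreducible representation without $\cH$-invariants, and $\nu_{n,x}$ is $\cH_c$-invariant. For each character $\chi$ of $K^+/K$ we have $\Lambda(\chi)=\chi(g)$, so $\nu_{n,x}$ is supported on $gK_c$. The theorem now follows from \eqref{eqmoment}. \qed

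\subsection{Proof of Proposition~\ref{propsph}}

Let $\CP_i$ be the intersection complexes of all the components. They are linked by smooth generic Hecke correspondences \cite[Sects.~2.2 and 3.5]{GN}. These commute with the action of $\bF$ at $x_0$, so the $\CP_i$ all have the same type.

We use two results of \cite[Theorem 4.2.1 and Sect.~7.3]{GN}. First, the summands of $\bigoplus_k\pH^k(H_V\uP_i)$ are intersection complexes, with constant coefficients, of components of local strata. Second, each $\uP_j$ has total multiplicity $d(V)=\dim V^{\cH_X}$ in the sum of these objects over $i$.

A quasimap in a non-basic local stratum degenerates exactly at the marked point. So the constant summands are precisely the $\uP_j$, and $\sigma$ is trivial. By adjunction, the multiplicity of $\uP_j$ in $T_V\uP_i$ equals that of $\uP_i$ in $T_{V^*}\uP_j$. Put $U=V^{\cH}$. It follows that for every $\CP_i\in\bQ$, the object $U\star\CP_i$ is a sum of exactly $d(V)$ sheaves $\CP_j$. Hence $U^{\otimes m}\star\CP$ has length $d(V)^m$.

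An irreducible constituent $U'$ of $U^{\otimes m}$ lies in $V'^{\cH}$ for some irreducible $V'\subset V^{\otimes m}$. So both $\dim U'$ and the length of $U'\star\CP$ lie between $1$ and $\dim V'$. The latter is bounded by a polynomial in $m$. Thus $d(V)^m$ and $(\dim U)^m$ agree up to polynomial factors, and $d(V)=\dim U$. \qed

\end{document}
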